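\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\blank}{{\diamond}}
\newcommand{\allblank}{\underline{\diamond}}
\newcommand{\Real}{\operatorname{Re}}

\title{Melting of quasicrystals in nearest-neighbour lattice-gas models\\ with exactly one phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\ge2$, we construct an aperiodic set of Wang tiles and determine the phase diagram of its lattice gas at all temperatures. The energy is the number of mismatches. Above a critical temperature, there is a unique Gibbs state. At and below it, every tiling gives rise to a non-periodic extremal Gibbs state that is a small perturbation of the tiling. Strictly below it, all periodic Gibbs states are mixtures of these, so that no pure phase is periodic. The transition is of first order, and the free energy is analytic everywhere else. The proof is a renormalization argument for a self-simulating tile set whose macro-tiles all have the same local statistics.
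\end{abstract}

\section{Introduction}

A quasicrystal~\cite{SBGC} is a solid with long-range order and no periodicity. The standard lattice models of such solids come from aperiodic tile sets~\cite{Berger,Radin}: tiles are regarded as particles, and each pair of neighbours that do not match costs one unit of energy. The configurations of zero energy are then non-periodic. It is much harder to say what happens at positive temperature.

Mi\k{e}kisz and Taati~\cite{MT} constructed a finite-range model on $\ZZ^4$ in which stacked Ammann tilings give rise to non-periodic Gibbs states at all sufficiently low temperatures. Their theorem does not say how far this phase extends, how it disappears, or what the other phases are. Their model also has a translation-invariant pure phase at every low temperature. We address the following question.
\begin{quote}
\emph{Is there a finite-range lattice-gas model that is a fluid above a critical temperature, is a quasicrystal with no periodic pure phase below it, and has no other phase transition?}
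\end{quote}

We first recall related work. Van Enter, Mi\k{e}kisz and Zahradn\'ik~\cite{EMZ} obtained non-periodic Gibbs states on $\ZZ^3$ with exponentially decaying interactions. As pointed out in~\cite{MT}, G\'acs's automaton~\cite{Gacs} yields a planar finite-range model with non-periodic Gibbs states. Finite-range examples with a unique ground-state measure are asked for in~\cite{MT,M26}. Balasubramanian, Davydova, Lin and Thorngren~\cite{BDLT} used iterated cluster expansions to prove the thermal and perturbative stability of a planar hierarchical memory, which is not translation-invariant. All these results concern low temperatures. The melting of Wang-tile models has been studied by simulation, which indicates a continuous transition for Ammann's tiles~\cite{LP,KR} and a first-order transition in a variant~\cite{AR}. We know of no rigorous determination of the phase diagram of such a model.

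We answer the question affirmatively in every dimension $d\ge2$, using nearest-neighbour interactions with a unique ground-state measure (Theorem~\ref{thm:main}). The conclusions of the main theorem of~\cite{MT} hold for our tilings on a half-line $\beta\ge\beta_c$ of inverse temperatures. This range is sharp, because the Gibbs state is unique for all $\beta<\beta_c$. The range of dimensions is also sharp, because one-dimensional finite-range models have a unique Gibbs state. There are three ingredients:
\begin{enumerate}[label=\arabic*)]
\item A self-simulating tile set in which small holes can be repaired, built by the method of Durand, Romashchenko and Shen~\cite{DRS}. We arrange that each small pattern occurs equally often in all macro-tiles, by adapting the masking of circuits from cryptography~\cite{ISW}. The relevance of pattern counts to stability was recognized by Mi\k{e}kisz~\cite{M97}. Information is also hidden from local perturbations in~\cite{BDLT}, by gauge symmetries.
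\item A coarse-graining transformation, modelled on that of Gaw\k{e}dzki, Koteck\'y and Kupiainen~\cite{GKK} for systems with finitely many ground states.
\item Disagreement percolation, in the form introduced by van den Berg~\cite{vdB}.
\end{enumerate}

Section~\ref{sec:informal} describes the model and the idea of the proof. The ingredients are stated in Section~\ref{sec:ingredients} and combined in Section~\ref{sec:construction}. Section~\ref{sec:main} derives the main theorem. The first two ingredients are proved in the appendices.

\section{Informal description}\label{sec:informal}

A Wang tile is a unit cube with coloured faces. Our particles are the tiles of an aperiodic set $A$, together with $q$ \emph{blank} tiles that match nothing. Every site of $\ZZ^d$ holds one particle, and
\[
H(\sigma)=\#\{\text{pairs of adjacent sites whose tiles do not match}\}.
\]
Tilings have zero energy, while a blank region has energy $d$ and entropy $\log q$ per site. As in the Potts model with many states~\cite{KS}, energy and entropy should balance near $d\beta=\log q$.

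Pirogov--Sinai theory does not apply, since there are uncountably many tilings and two of them may differ on a very thin set. Instead, we use the fact that every tiling consists of large macro-tiles which obey the same rules as the tiles. A defect among the macro-tiles requires many defects among the tiles, so the effective temperature decreases when we pass to macro-tiles.

The danger is that the small defects have a free energy which depends on the surrounding tiles. It acts as a chemical potential on macro-tiles, and could grow from one scale to the next until it destroys the order. Our macro-tiles all contain the same small patterns in the same numbers, so this chemical potential is a constant. The remaining fields only distinguish blanks from tiles, and one position of the hierarchical grid from another. We follow these fields through all scales, and discard a candidate phase once its field is large. This procedure works at every temperature, including the critical one.

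\section{Ingredients of the construction}\label{sec:ingredients}

Fix $d\ge2$. Distances are measured in the maximum norm, and $V^{+t}$ is the set of sites within distance $t$ of $V$. A set is \emph{$t$-connected} if it is connected by steps of length at most $t$, and its \emph{$t$-clusters} are its maximal $t$-connected subsets. The words \emph{adjacent} and \emph{connected}, when unqualified, refer to nearest neighbours. Put $\Delta(\sigma,z)=\{v:\sigma_v\ne z_v\}$. Following~\cite{MT}, we say that $\sigma$ has the \emph{range-$r$ sea-island picture} with respect to $z$ if $\Delta(\sigma,z)$ has no infinite $r$-cluster and its complement has exactly one infinite connected component. A measure is \emph{periodic} if it is invariant under a finite-index subgroup of $\ZZ^d$.

In any Gibbs state, the types of the blanks are independent and uniform given everything else. We therefore merge them into one symbol $\blank$ of a priori weight $q$. We write $\pi_N$ for the Gibbs measure on $\TT_N=(\ZZ/N\ZZ)^d$, $Z_N$ for its partition function, and $p(\beta)=\lim N^{-d}\log Z_N$ for the pressure. A comparison of boundary terms shows that the marginal $\mu_N$ of any Gibbs state on a cube of side $N$ satisfies
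\begin{equation}\label{eq:density}
\mu_N\le e^{3d\beta N^{d-1}}\pi_N .
\end{equation}
We use the following standard facts~\cite{Georgii}. Every Gibbs state has a unique decomposition into extremal ones. Conditioning on a tail-measurable variable preserves the Gibbs property. The pressure is convex, and the energy densities of the translation-invariant Gibbs states fill the interval $[-p'(\beta+),-p'(\beta-)]$.

\subsection{A balanced self-simulating tile set}

A pattern of tiles is \emph{valid} if all adjacent tiles match.

\begin{theorem}[Balanced tile set]\label{thm:tiles}
For every integer $R\ge2$, there are $L\ge10R$, a non-empty finite tile set $A$, and an injective map $S\colon A\to A^{[0,L)^d}$, whose values are called macro-tiles, with the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Every macro-tile is valid. The macro-tiles $S(a)$ and $S(a')$ match in a given direction if and only if $a$ and $a'$ do.
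\item For every valid pattern on a box with all sides at least $2L$, there is exactly one $u\in[0,L)^d$ such that all blocks $u+LB+[0,L)^d$, $B\in\ZZ^d$, contained in the box carry macro-tiles.
\item If $Q$ is a box with sides at most $R$, every valid pattern on $Q^{+1}\setminus Q$ has exactly one valid extension to $Q^{+1}$.
\item For every function $g$ on $A^{[-R,R]^d}$, the sum $\sum_{v\in[0,L)^d}g(x|_{v+[-R,R]^d})$ is the same for all valid patterns $x$ on $[-R,L+R)^d$ that carry a macro-tile on $[0,L)^d$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{apx:tiles}. Let $X$ be the set of valid tilings of $\ZZ^d$ by $A$, and let $\overline X=X\cup\{\allblank\}$, where $\allblank$ is the all-blank configuration. By (T1) and compactness, $X$ is non-empty. By (T1) and (T2), for each $k$, every $z\in X$ is in exactly one way a translate of some $S^k(z')$, $z'\in X$, by a vector in $[0,L^k)^d$. This vector is the \emph{offset of order $k$} of $z$.

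\begin{corollary}[Ground states]\label{cor:ground}
No tiling has a non-zero period. The subshift $X$ is minimal and uniquely ergodic. If $z,z'\in\overline X$ are distinct, then $\Delta(z,z')$ has an infinite $1$-cluster.
\end{corollary}

\begin{proof}
A period preserves all offsets, so it lies in $L^k\ZZ^d$ for every $k$.

Fix a cubic pattern of side at most $L^k$. The number of its occurrences with lower corner in a given macro-tile of order $k$ depends only on that macro-tile and its neighbours. By (T4), the number with lower corner in a macro-tile of order $k+1$ is the same for all such macro-tiles in all tilings. This gives minimality and unique ergodicity.

If the last claim fails, then $z$ and $z'$ are tilings. Copying $z'$ into $z$ on one finite cluster produces two tilings that differ on a finite non-empty set. They have the same offsets, and for large $k$ their preimages under $S^k$ differ only inside a box of side $2$. This contradicts (T3).
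\end{proof}

From now on, we set
\[
m=24\cdot21^d,\qquad \ell=10m,\qquad R=m\ell,
\]
and fix the corresponding $A$, $L$ and $S$.

\subsection{Coarse-graining of models with holes}

Consider a non-empty finite set of \emph{labels}, consisting of \emph{tile labels} and possibly the blank label. The alphabet $\cA$ contains a symbol $(\lambda,a)$ for each tile label $\lambda$ and each $a\in A$. It also contains $\blank$ if the blank label is present. A \emph{configuration} $x$ assigns to each site a symbol or a \emph{hole}, in such a way that adjacent symbols have the same label and, unless they are blank, matching tiles. A \emph{cluster} of $x$ is an $\ell$-cluster of its holes.

A \emph{hole model with parameter $\tau$} assigns to each configuration on $\TT_N$, for all sufficiently large powers $N$ of $L$, a weight
\[
W(x)=\prod_{v\text{ not a hole}}e^{-h(x_v)}\prod_{\gamma\text{ a cluster of }x}w(\gamma,x).
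\]
We require that $Z=\sum_xW(x)$ be positive, and that:
\begin{enumerate}[label=(M\arabic*)]
\item The \emph{field} $h$ depends only on the label, and $|\min h|\le1$.
\item The weight $w(\gamma,x)$ depends only on $\gamma$ and $x|_{\gamma^{+10}}$, and is invariant under translations. For a fixed finite $\gamma$, it is the same on all sufficiently large tori.
\item Either $w(\gamma,x)=0$ or $e^{-b|\gamma|}\le w(\gamma,x)\le e^{-\tau|\gamma|}$, where $b$ is a constant of the model.
\end{enumerate}

Put $\eta=\tau/(8m^d)$. A \emph{splitting} divides the labels into \emph{strong} labels, which must have $h\le2\eta$, and \emph{weak} labels, which must have $h\ge\eta$. The \emph{children} of a strong tile label $\lambda$ are the pairs $(\lambda,u)$ with $u\in[0,L)^d$. A strong blank label is its own child. Weak labels have no children.

For $B\in\TT_{N/L}$, define the \emph{cell} $C_B=LB+[0,L)^d\subseteq\TT_N$. The symbol $((\lambda,u),a)$ at $B$ \emph{stands for} the pattern $S(a)$, with label $\lambda$, on the block $u+C_B$. A blank at $B$ stands for blanks on the block $C_B$.

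\begin{theorem}[Coarse-graining]\label{thm:rg}
There is a constant $\tau_*$, depending only on $d$ and $L$, with the following property. Consider a hole model with $\tau\ge\tau_*\log(|\cA|+1)$, and a splitting. There is a function $h^*$ on the strong labels with
\begin{equation}\label{eq:flow}
|h^*(\lambda)-L^dh(\lambda)|\le L^de^{-\tau/5},
\end{equation}
and, for each $c$ with $|c-\min h^*|\le1$, a hole model $W'$ with parameter $2\tau$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item The labels of $W'$ are the children of the strong labels. The children of $\lambda$ have field $h^*(\lambda)-c$.
\item The partition functions on $\TT_N$ and $\TT_{N/L}$ satisfy $Z=Ke^{-c(N/L)^d}Z'$, where $K$ depends only on $\tau$ and $N$.
\item There is a coupling of $x\sim W/Z$, $x'\sim W'/Z'$ and a Bernoulli set $E\subseteq\TT_N$ of density $e^{-\tau/4}$, in which $E$ is independent of $x'$, and $x$ agrees outside $E^{+R}$ with all the patterns for which the symbols of $x'$ stand.
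\item If $W(x)>0$, there is an $x'$ with $W'(x')>0$ such that $x'_B$ stands for a pattern of $x$ whenever all sites within distance $5L$ of $LB$ carry strong labels.
\item The formulas for $h^*$ and $w'$ extend holomorphically to complex $h$, $w$ and $c$. The bounds \eqref{eq:flow} and $|w'(\gamma,\cdot)|\le e^{-2\tau|\gamma|}$ remain true provided that $|w(\gamma,\cdot)|\le e^{-\tau|\gamma|}$, that $|c|\le3L^d$, and that $\Real h$ satisfies \textup{(M1)} and the splitting inequalities.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{apx:rg}.

\subsection{Sparse sets and disagreement percolation}

For a large number $\tau_0$, put $\tau_k=2^k\tau_0$ and $\rho_k=e^{-\tau_k/4}$. Independently for all $k\ge0$ and $v\in\ZZ^d$, select the \emph{level-$k$ cube} of radius $L^{k+1}$ centred at $v$ with probability $\rho_k$. Let $\cB$ be the union of the selected cubes. Given $\delta\in(0,1/10]$ and an integer $r\ge1$, we assume that $\tau_0$ is so large that
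\begin{equation}\label{eq:theta}
\theta:=2r^d\sum_{k\ge0}s_k^{3d+1}\rho_k^{1/2}\le\delta,\qquad\text{where }s_k=3L^{k+1}.
\end{equation}
In particular, a given site belongs to $\cB$ with probability less than $\delta$.

\begin{lemma}[Sparseness]\label{lem:sparse}
Under any coupling of two copies of $\cB$, their union almost surely has no infinite $r$-cluster. Almost surely, the complement of every subset of $\cB$ has exactly one infinite connected component.
\end{lemma}

\begin{proof}
A \emph{chain} is a sequence of distinct cubes, each assigned to one of the two copies, in which consecutive cubes are within distance $r$. By Cauchy--Schwarz, a chain with levels $k_1,\dots,k_j$ is selected with probability at most $\prod_i\rho_{k_i}^{1/2}$. At most $(rs_ks_{k'})^d$ cubes of level $k'$ lie within distance $r$ of a cube of level $k$. Hence, summing over selected chains of length $j$ whose first cube contains a given site,
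\begin{equation}\label{eq:chains}
\mathbb E\sum_{\text{chains}}\ \prod_{i\le j}s_{k_i}^{d+1}\le\theta^j .
\end{equation}
Bounded sets almost surely meet only finitely many selected cubes, so the first claim follows. Since $\sum_is_{k_i}\le\prod_is_{k_i}$, the $1$-cluster of $\cB$ at $v\neq0$ has diameter at least $|v|$ with probability at most $|v|^{-d-1}$. Almost surely, this happens for only finitely many $v$.

We use two facts about a finite set $V$ (see~\cite{Timar}). Consider only the sites in the infinite component of its complement. If $V$ is $1$-connected, those at distance $1$ from $V$ form a connected set. If $V$ is connected, those adjacent to $V$ form a $1$-connected set.

Let $\Delta\subseteq\cB$. Apply the first fact to a cube together with the $1$-clusters of $\Delta$ within distance $1$ of it. Every cube is thus enclosed by a connected subset of $\Delta^c$, so $\Delta^c$ has at most one infinite component. If it had none, the second fact would similarly enclose every cube by a $1$-connected subset of $\Delta$. There would then be arbitrarily distant sites $v$ whose $1$-cluster has diameter at least $|v|$.
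\end{proof}

\begin{lemma}[Swapping; cf.~\cite{vdB}]\label{lem:swap}
Let $\Lambda\subseteq\Lambda'$ be finite, and let $\mu,\mu'$ satisfy the DLR equations in $\Lambda'$. Let $\mathcal G$ be the event that, for some $V$ with $\Lambda\subseteq V\subseteq\Lambda'$, at most $M$ sites of $\Delta(\sigma,\sigma')\setminus V$ are adjacent to $V$. Then every event $G$ on $\Lambda$ satisfies
\[
\mu(G)\le e^{4d\beta M}\mu'(G)+(\mu\otimes\mu')(\mathcal G^c).
\]
\end{lemma}

\begin{proof}
On $\mathcal G$, exchange $\sigma$ and $\sigma'$ inside the first suitable $V$ in a fixed order. This preserves $\Delta(\sigma,\sigma')$, so it is an involution. It preserves the total number of blanks and changes the total energy by at most $4dM$.
\end{proof}

A Gibbs state is \emph{attached} to $z\in\overline X$ if it can be coupled with $\cB$ so that $\Delta(\sigma,z)\subseteq\cB$. Such a state agrees with $z$ at each site with probability greater than $1-\delta$, and has the range-$r$ sea-island picture. Let $X_\beta$ be the set of $z\in\overline X$ that have an attached Gibbs state at inverse temperature $\beta$.

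\begin{corollary}[Attached states]\label{cor:attached}
For $z\in X_\beta$, the attached state $\nu_z$ is unique and extremal. The set $\{(\beta,z):z\in X_\beta\}$ is closed, and $X_\beta$ is translation-invariant. The map $z\mapsto\nu_z$ is continuous, injective, and commutes with translations.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:sparse}, independent samples from two states attached to $z$ have no infinite cluster of disagreements. Lemma~\ref{lem:swap} with $M=0$ and $\Lambda'\uparrow\ZZ^d$ shows that the states coincide. The same argument applies to $\nu_z$ and its conditioning on a tail event, so $\nu_z$ is extremal. Being attached is preserved by translations and by limits in $\beta$, $z$ and the state. Together with uniqueness, this gives continuity. Finally, $z_v$ is the only symbol of probability greater than $1/2$ at $v$.
\end{proof}

\section{Construction: combining the ingredients}\label{sec:construction}

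Put $a_k=2+\log(L^{dk}|A|+2)$.

\begin{enumerate}[label=(\roman*)]
\item Choose $\tau_0$ so that \eqref{eq:theta} holds, $e^{\tau_0/5}\ge8L^d$, and $\tau_k\ge\max(\tau_*,4)\,a_k$ for all $k$. We also require $\sum_{\gamma\ni0}e^{-\tau_0|\gamma|/2}\le1$, where the sum is over finite $\ell$-connected sets. Let $\beta_1=5\tau_0$, and take any $q\ge|A|e^{d(\beta_1+1)+\tau_0}$.

\item For $\beta\ge\beta_1$, call an edge \emph{bad} if it joins a blank to a tile of $A$, or joins two mismatched tiles of $A$. On a torus, $H$ is the sum of $d$ per blank, $1/2$ per bad edge of the first kind, and $1$ per bad edge of the second kind. Replace the endpoints of bad edges by holes. The image of $\pi_N$ is a hole model with one tile label and the blank label. Their fields are $0$ and $d\beta-\log q$, shifted by a common constant so that (M1) holds. The weight of a cluster is the sum over its fillings. Each filling has at least $|\gamma|/2$ bad edges, so
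\[
w(\gamma,x)\le\big(e(|A|+1)e^{-\beta/4}\big)^{|\gamma|}\le e^{-\tau_0|\gamma|}.
\]

\item For $\beta\le\beta_1+1$, we may instead replace all tiles of $A$ by holes. After removing the factor $(qe^{-d\beta})^{N^d}$, we obtain a hole model with only the blank label, with $h=0$, and with $w(\gamma,x)\le(|A|e^{d\beta}/q)^{|\gamma|}\le e^{-\tau_0|\gamma|}$.

\item Every $\beta>0$ thus gives a hole model $W_0$ with parameter $\tau_0$. Iterating Theorem~\ref{thm:rg}, with any permitted splittings and constants $c_k$, gives models $W_k$ with fields $h_k$ and parameters $\tau_k$. We identify the tile labels of level $k$ with offsets in $[0,L^k)^d$, the child $(o,u)$ of $o$ being $o+L^ku$. The alphabet of level $k$ has at most $L^{dk}|A|+1$ symbols, so the hypothesis of the theorem holds at every step. A label \emph{survives} if it has descendants at all later levels.

\item Fix $n$, let $N$ be a large power of $L$, and put $N_k=N/L^k$. Sample $x_n$ on $\TT_{N_n}$. Then sample $(x_k,E_k)$ given $x_{k+1}$ for $k=n-1,\dots,0$, using Theorem~\ref{thm:rg}(c). Finally, sample $\sigma$ given $x_0$. Under the resulting law $\PP$, we have $\sigma\sim\pi_N$, and $x_n,E_0,\dots,E_{n-1}$ are independent.
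\end{enumerate}

By iteration, the symbol $(o,a)$ at a site $B$ of level $n$ stands for $S^n(a)$ on $o+L^nB+[0,L^n)^d$, and a blank stands for blanks on $L^nB+[0,L^n)^d$. Since $R+2\le L$, downward induction on the level gives
\begin{equation}\label{eq:decode}
\sigma\text{ agrees with all these patterns of }x_n\text{ outside }\bigcup_{k<n}(L^kE_k)^{+L^{k+1}}.
\end{equation}
The exceptional set is built like $\cB$, with fewer levels and fewer possible centres. Below, the constants in $O(\cdot)$ may depend on everything except $N$.

\begin{lemma}[Estimates at level $n$]\label{lem:top}
The partition function $Z^{(n)}$ of $W_n$ on $\TT_{N_n}$ satisfies $|\log Z^{(n)}|\le a_nN_n^d+O(N^{d-1})$, and
\begin{equation}\label{eq:holes}
\PP\big(x_n\text{ has at least }2a_n\tau_n^{-1}N_n^d\text{ holes}\big)\le\exp\big(-a_nN_n^d+O(N^{d-1})\big).
\end{equation}
For each strong label $\lambda$ of level $n$, there is a configuration $y$ with label $\lambda$ at all but $O(N^{d-1})$ sites such that
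\begin{equation}\label{eq:seam}
\PP(x_n=y)\ge\exp\big(-(a_n+\tau_n)N_n^d-O(N^{d-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda$ be any label of level $n$. Take a tiling with offset $\lambda$ of order $n$, or $\allblank$ if $\lambda$ is blank, and put its restriction to $[0,N)^d$ on the torus. All ancestors of $\lambda$ are strong. Applying Theorem~\ref{thm:rg}(d) $n$ times, we obtain a configuration $y$ of positive weight that has label $\lambda$ outside a bounded neighbourhood of the boundary of the cube. By (M3),
\[
W_n(y)\ge\exp\big(-h_n(\lambda)N_n^d-O(N^{d-1})\big).
\]
A label of minimal field gives $Z^{(n)}\ge\exp(-N_n^d-O(N^{d-1}))$. On the other hand, counting configurations shows that those with at least $t$ holes have total weight at most $\exp((a_n-1)N_n^d-\tau_nt)$. All three claims follow.
\end{proof}

\begin{proposition}[Decomposition of invariant states]\label{prop:decomposition}
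Every translation-invariant Gibbs state $\mu$ equals $\int\nu_z\,\mathfrak p(dz)$ for a translation-invariant probability measure $\mathfrak p$ on $X_\beta$. For $\mathfrak p$-almost every $z\in X$, all offsets of $z$ are surviving labels.
\end{proposition}

\begin{proof}
Fix $n$. Let $\tilde\PP$ be $\PP$ reweighted by the density $\mu_N(\sigma)/\pi_N(\sigma)$. By \eqref{eq:density}, its relative entropy with respect to $\PP$ is $O(N^{d-1})$. By \eqref{eq:density} and \eqref{eq:holes}, the expected density of holes in $x_n$ under $\tilde\PP$ is at most $2a_n/\tau_n+o(1)$.

Divide the torus into the windows $L^{n+1}B+[0,L^{n+1})^d$. For a window $U$, let $E|_U$ denote the restriction of $(L^kE_k)_{k<n}$ to $U$. Under $\PP$, these restrictions are independent of each other and of $x_n$. The chain rule and the superadditivity of relative entropy with respect to a product measure give
\[
\sum_U\mathrm{KL}\big(\tilde\PP_{x_n,E|_U}\,\big\|\,\tilde\PP_{x_n}\otimes\PP_{E|_U}\big)=O(N^{d-1}).
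\]
There are of order $N^d$ windows. For $N$ large enough, Markov's and Pinsker's inequalities therefore provide a window $U$ with two properties. First, the law of $(x_n,E|_U)$ is within $1/n$ in total variation of the product above. Second, $x_n$ has a hole at one of the $L^d$ sites corresponding to $U$ with probability at most $7L^da_n/\tau_n$.

Move the origin to a point of $L^n\ZZ^d$ nearest to the centre of $U$. If $U$ has no hole, the symbols of $x_n$ stand for a valid or all-blank pattern on $[-L^n,L^n]^d$. The cubes in \eqref{eq:decode} that meet this region are determined by $E|_U$.

Now let $n\to\infty$ and take a subsequential limit of the joint law of $\sigma$, this pattern and these cubes. The probability that a given site is covered by a cube of level at least $k$ is at most $\sum_{j\ge k}s_j^d\rho_j+1/n$, so \eqref{eq:decode} passes to the limit. After adding independent cubes at the remaining centres, we obtain a triple $(\sigma,z,\cB)$ such that
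\[
\sigma\sim\mu,\qquad z\in\overline X,\qquad z\text{ is independent of }\cB,\qquad\Delta(\sigma,z)\subseteq\cB .
\]
If $z$ is a tiling, each of its offsets is an ancestor of labels of arbitrarily high levels, and so survives.

Let $\Lambda$ be finite. Given $\sigma|_{\Lambda^c}$, take two conditionally independent copies $(z,\cB)$ and $(z',\cB')$. Then $\Delta(z,z')\subseteq\Lambda\cup\cB\cup\cB'$, so $z=z'$ by Lemma~\ref{lem:sparse} and Corollary~\ref{cor:ground}. Thus $z$ is almost surely a tail-measurable function of $\sigma$. The conditional law of $\sigma$ given $z$ is therefore a Gibbs state. It is attached to $z$ because $z$ and $\cB$ are independent. The law $\mathfrak p$ of $z$ is translation-invariant by Corollary~\ref{cor:attached} and the uniqueness of the extremal decomposition.
\end{proof}

\section{Gibbs states at all temperatures}\label{sec:main}

Define
\[
\beta_c=\inf\{\beta>0:-p'(\beta+)\le d/2\}.
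\]
This is finite, since the existence of tilings gives $p\ge0$. For $\beta\le\beta_1$, step (iii) and Proposition~\ref{prop:decomposition} show that $\nu_{\allblank}$ is the only translation-invariant Gibbs state. Its energy density is at least $(1-\delta)d$, so $\beta_c\ge\beta_1$.

\begin{lemma}[Stable configurations]\label{lem:stable}
We have $X_\beta=\{\allblank\}$ for $\beta<\beta_c$, $X_{\beta_c}=\overline X$, and $X_\beta=X$ for $\beta>\beta_c$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:decomposition}, $X_\beta$ is non-empty. If it contains a tiling, then by minimality it contains $X$. Averaging $\nu_z$ over the invariant measure on $X$ then gives a translation-invariant Gibbs state with energy density at most $2\delta d$. This forces $\beta\ge\beta_c$. If $X_\beta$ contains $\allblank$, there is such a state with energy density at least $(1-\delta)d$, and convexity forces $\beta\le\beta_c$. The claim at $\beta_c$ follows by taking limits from both sides.
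\end{proof}

\begin{lemma}[Surviving labels]\label{lem:survival}
The following hold for all permitted choices in step \textup{(iv)}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\beta<\beta_c$, then from some level on there are no tile labels.
\item If $\beta>\beta_c$, then from some level on there is no blank label. Moreover, every tile label $\lambda$ of every level $k$ satisfies $h_k(\lambda)-\min h_k\le4e^{-\tau_k/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y$ as in \eqref{eq:seam}, Jensen's inequality gives
\[
Z_N(\beta')/Z_N(\beta)\ge\PP(x_n=y)\exp\big(-(\beta'-\beta)\,\mathbb E[H\mid x_n=y]\big).
\]
Suppose that every level has a tile label, and hence a strong tile label. For the corresponding $y$, \eqref{eq:decode} gives $\mathbb E[H\mid x_n=y]\le2\delta dN^d+O(N^{d-1})$. Thus, for $\beta'>\beta$,
\[
p(\beta')-p(\beta)\ge-2\delta d(\beta'-\beta)-(a_n+\tau_n)L^{-dn}.
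\]
Letting $n\to\infty$ yields $-p'(\beta+)\le2\delta d$, so $\beta\ge\beta_c$. If every level has the blank label, the same argument with $\beta'<\beta$ yields $-p'(\beta-)\ge(1-\delta)d$, so $\beta\le\beta_c$.

It remains to bound the fields for $\beta>\beta_c$. In Proposition~\ref{prop:decomposition}, $\mathfrak p$ is then an invariant measure on $X$, so every offset has positive probability. Hence every tile label survives. Put $\hat h_k=h_k-\min h_k$. By \eqref{eq:flow}, each child $\lambda'$ of $\lambda$ satisfies
\[
\hat h_{k+1}(\lambda')\ge L^d\big(\hat h_k(\lambda)-2e^{-\tau_k/5}\big).
\]
If $\hat h_k(\lambda)>4e^{-\tau_k/5}$, then $\hat h$ grows along the descendants of $\lambda$ by a factor of at least $L^d/2$ per level. The bound on strong fields only doubles. So $\lambda$ would not survive.
\end{proof}

\begin{proposition}[Uniqueness in the fluid phase]\label{prop:unique}
For $\beta<\beta_c$, the only Gibbs state is $\nu_{\allblank}$.
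\end{proposition}

\begin{proof}
Fix a level $n$ with only the blank label, and let $E_n$ be the set of holes of $x_n$. Its clusters form a hard-core gas with activities at most $e^{-(\tau_n-1)|\gamma|}$. Summing over the families of clusters that cover a set $V$, each of which meets $V$, gives
\[
\PP(V\subseteq E_n)\le e^{-(\tau_n/2-1)|V|}\prod_{\gamma\cap V\ne\varnothing}\big(1+e^{-\tau_n|\gamma|/2}\big)\le\rho_n^{|V|}.
\]
By \eqref{eq:decode}, the non-blank sites of $\sigma$ are covered by the level-$k$ cubes centred in $L^kE_k$, for $k\le n$. These cubes have bounded size. Take two independent samples of $\PP$. The count leading to \eqref{eq:chains} shows that
\begin{equation}\label{eq:disjoint}
(\PP\otimes\PP)\big(\text{there are $J$ chains of length $t$ with no cube in common}\big)\le(N^d\theta^t)^J .
\end{equation}

Let $\mu$ be any Gibbs state, and write $\Lambda_\alpha=[-\alpha N,\alpha N]^d$. We prove by downward induction on $j=d-1,\dots,0$ that, for some $\alpha\in(0,1/4]$ and $C>0$,
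\begin{equation}\label{eq:bootstrap}
\mu(G)\le e^{CN^j}\pi_N(G)+o(1)\qquad\text{uniformly over events $G$ on }\Lambda_\alpha .
\end{equation}
For $j=d-1$, this is \eqref{eq:density}. Assume it for some $j\ge1$. A chain from $\Lambda_{\alpha/4}^{+1}$ to the complement of $\Lambda_{\alpha/2}$ has length at least a constant times $N$. Take $J=\lceil C'N^{j-1}\rceil$ with $C'$ large. By \eqref{eq:disjoint}, with probability $1-o(e^{-CN^j})$ there are fewer than $J$ such chains with no cube in common. By Menger's theorem, all such chains can then be destroyed by removing fewer than $J$ cubes.

Let $V$ consist of $\Lambda_{\alpha/4}$ and all sites reachable from it through disagreements lying outside the removed cubes. Then $V\subseteq\Lambda_{\alpha/2}$, and every disagreement adjacent to $V$ from outside lies in a removed cube. So the event $\mathcal G$ of Lemma~\ref{lem:swap} occurs, with $\Lambda=\Lambda_{\alpha/4}$, $\Lambda'=\Lambda_{\alpha/2}$ and $M=Js_n^d$. Hence $(\pi_N\otimes\pi_N)(\mathcal G^c)=o(e^{-CN^j})$. By \eqref{eq:bootstrap} and Fubini's theorem, $(\mu\otimes\pi_N)(\mathcal G^c)=o(1)$. Lemma~\ref{lem:swap} now gives \eqref{eq:bootstrap} for $j-1$.

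Every limit point of $\pi_N$ is a translation-invariant Gibbs state, and so equals $\nu_{\allblank}$. The case $j=0$ therefore gives $\mu\le e^C\nu_{\allblank}$. Since $\nu_{\allblank}$ is extremal, $\mu=\nu_{\allblank}$.
\end{proof}

\begin{proposition}[Analyticity]\label{prop:analytic}
The pressure is analytic at every $\beta_0\in(0,\infty)\setminus\{\beta_c\}$.
\end{proposition}

\begin{proof}
One of steps (ii) and (iii) defines $W_0$ holomorphically on a complex neighbourhood of $\beta_0$, with the same bound on $|w|$. At $\beta_0$, run the iteration with $\min h_k=0$, calling a label strong when its field is at most $3\eta/2$ for the current value of $\eta$. By Lemma~\ref{lem:survival}, some level $n$ has only the blank label or only tile labels, and $|h_n|\le1/2$. By continuity and Theorem~\ref{thm:rg}(e), the same splittings and constants $c_k$, $k<n$, may be used on a complex neighbourhood of $\beta_0$ on which $|h_n|\le1$. Put
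\[
\Omega(t)=\{\beta_0+\alpha\cos\xi:|\operatorname{Im}\xi|<t\},\qquad I=[\beta_0-\alpha,\beta_0+\alpha],
\]
with $\alpha>0$ so small that $\Omega(1)$ lies in this neighbourhood and $\beta_c\notin I$.

From level $n$ on, declare every label strong, and let $c_k$ be the value of $h_k^*$ at one fixed label. Put $t_n=1$ and $t_{k+1}=(1-2^{-k-1})t_k$. We show by induction that $|h_k|\le1$ on $\Omega(t_k)$, so that the iteration can be continued there.

Suppose this holds for $k$. By \eqref{eq:flow}, we have $|c_k|\le2L^d$ and $|h_{k+1}|\le4L^d$ on $\Omega(t_k)$. The function $h_{k+1}$ vanishes at some label, and its differences do not depend on $c_k$. Hence $|h_{k+1}|\le4e^{-\tau_{k+1}/5}$ on $I$. Indeed, this is trivial if there is only the blank label, and is Lemma~\ref{lem:survival}(b) otherwise. In particular, $c_k$ is a permitted choice on $I$. The three-lines theorem in the variable $\xi$ now gives, on $\Omega(t_{k+1})$,
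\[
|h_{k+1}|\le4L^d\exp\big(-2^{-k-1}\tau_{k+1}/5\big)=4L^de^{-\tau_0/5}\le1 .
\]

Since $t_\infty=\lim t_k$ is positive, the functions $c_k$ are holomorphic and uniformly bounded on the neighbourhood $\Omega(t_\infty)$ of $\beta_0$. By Theorem~\ref{thm:rg}(b) and the bound on $\log Z^{(k)}$ in Lemma~\ref{lem:top}, the pressure on $I$ differs by an affine function from
\[
-\sum_{k\ge0}L^{-d(k+1)}c_k(\beta).
\]
This series converges uniformly on $\Omega(t_\infty)$.
\end{proof}

These results add up to the main theorem.

\begin{theorem}[Phase diagram of a quasicrystal]\label{thm:main}
For every $d\ge2$, there is a finite set $A$ of Wang tiles whose tilings form a minimal, uniquely ergodic subshift $X$ with no non-zero periods, and for which the following holds. Let $\delta\in(0,1/10]$ and $r\ge1$, and add a sufficiently large number $q$ of blank tiles. Then the lattice gas whose energy is the number of mismatches has a critical point $\beta_c\in(0,\infty)$ such that:
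\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\beta\le\beta_c$, there is a translation-invariant extremal Gibbs state $\nu_{\allblank}$ in which the density of blanks exceeds $1-\delta$. For $\beta<\beta_c$, it is the only Gibbs state.
\item For $\beta\ge\beta_c$ and every $z\in X$, there is an extremal Gibbs state $\nu_z$ with
\[
\sup_{v\in\ZZ^d}\nu_z(\sigma_v\ne z_v)<\delta,
\]
under which $\sigma$ almost surely has the range-$r$ sea-island picture with respect to $z$. The map $z\mapsto\nu_z$ is continuous, injective, and commutes with translations. In particular, no $\nu_z$ has a non-zero period.
\item For $\beta>\beta_c$, every periodic Gibbs state is a mixture of the states $\nu_z$, $z\in X$. Exactly one Gibbs state is translation-invariant, and no extremal Gibbs state is periodic. At $\beta_c$, every periodic Gibbs state is a mixture of these states and $\nu_{\allblank}$.
\item The pressure is real-analytic on $(0,\beta_c)$ and on $(\beta_c,\infty)$. At $\beta_c$, its derivative jumps by at least $(1-3\delta)d$.
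\end{enumerate}
Moreover, with $q$ fixed, \textup{(b)} holds with any other values of $\delta$ and $r$ once $\beta$ is large enough.
\end{theorem}

\begin{proof}
The statement about $X$ is Corollary~\ref{cor:ground}. Parts (a) and (b) follow from Corollary~\ref{cor:attached}, Lemma~\ref{lem:stable} and Proposition~\ref{prop:unique}.

For translation-invariant states, (c) follows from Proposition~\ref{prop:decomposition} and unique ergodicity. A periodic state is bounded by a multiple of the average of its translates, so its extremal components are among the same states. If it were extremal and $\beta>\beta_c$, it would equal some $\nu_z$ with $z\in X$, contradicting (b).

Part (d) follows from Proposition~\ref{prop:analytic} and the two energy densities in the proof of Lemma~\ref{lem:stable}.

For the last assertion, increase $\tau_0$. Step (ii) requires only $\beta\ge5\tau_0$ and imposes no condition on $q$. Proposition~\ref{prop:decomposition} then provides a state attached, with the sparser set $\cB$, to some $z$. It is also attached in the original sense. So for $\beta>\beta_c$ we have $z\in X$, and the state is $\nu_z$. Minimality extends this to every tiling.
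\end{proof}

\section{Discussion}

In these models, order on all length scales appears at a single temperature. There is no cascade of periodic phases with growing periods, a possibility raised for hierarchical tilings by~\cite{M90}.

For $\beta\ge\beta_c$, our classification covers the periodic Gibbs states and their extremal components, as is usual in Pirogov--Sinai theory. We have not determined whether there are further non-periodic states, for instance states with interfaces. Our tile set is also very large, in contrast to the $17$ symbols of~\cite{MT}, and the method says nothing about the planar lattice gas of Ammann's tiles. It would be interesting to find a small tile set with the same phase diagram, or one whose melting transition is provably continuous.

\appendix
\section*{Appendix}

\section{Construction of the balanced tile set}\label{apx:tiles}

We prove Theorem~\ref{thm:tiles}. The fixed-point argument and the use of overlapping windows to repair holes are from~\cite{DRS}. The masking step provides (T4).

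A \emph{board} is a cube of \emph{nodes}, which are unit cubes, each equipped with a relation in $\{0,1\}^{2d}$. A \emph{solution} puts a bit on every face, shared by the nodes on its two sides, so that all relations hold. The \emph{state} of a node is the list of its $2d$ bits. Wires, branchings, crossings and Boolean gates are particular relations. Unused faces are forced to carry $0$.

\subsection{The unmasked board}

Let $M$ be a Turing machine and $n$ a large integer. The word length $b=O(\log n)$ will be specified below. Let $A_M$ be the set of tuples $a=(a^{\pm1},\dots,a^{\pm d})$ of $b$-bit words such that $M$ accepts $(n,a)$ within $\sqrt n$ steps. We regard $a$ as a tile with colour $a^{\pm\alpha}$ on the face $\pm\alpha$.

Put $t=2^{2d+2}$. We subdivide $a$ into $t^d$ \emph{pieces} $(i,a)$, with $i\in(\ZZ/t\ZZ)^d$. The colours of a piece on its faces $-\alpha$ and $+\alpha$ are, respectively,
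\[
\begin{cases}(i,a^{-\alpha})&\text{if }i_\alpha=0,\\(i,a)&\text{otherwise,}\end{cases}
\qquad\qquad
\begin{cases}(i+e_\alpha,a^{+\alpha})&\text{if }i_\alpha=t-1,\\(i+e_\alpha,a)&\text{otherwise.}\end{cases}
\]
Matching pieces assemble uniquely into cubes of side $t$, which behave like the tiles of $A_M$.

We draw a board of side $n$ whose solutions correspond bijectively to the pieces and display their colours on the boundary. It has one free source for each bit of $(i,a)$, and the following circuits in disjoint regions:
\begin{itemize}
\item the space-time diagram of $M$ on $(n,a)$, with $n$ hard-wired, which is required to accept;
\item a circuit computing the binary digits of $i_1+\dots+i_d\bmod t$;
\item against each side $\pm\alpha$, a circuit with input $(i_\alpha,a)$ that displays the $\alpha$-th index and the second component of the colour.
\end{itemize}
The other indices are brought to that side by plain wires. Opposite sides use the same positions. Outside the circuits, wires carry single bits of $(i,a)$, and at most two wires use any node. Consequently,
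\begin{equation}\label{eq:types}
\text{the state of each node is a function of $i$ alone, or of $(i_\alpha,a)$ for a single $\alpha$.}
\end{equation}
The space-time diagram is a periodic array of side $O(\sqrt n)$, apart from its input and its border. The other circuits, and the list of the wires' corners, have size polynomial in $\log n$. So everything fits for large $n$, and the relation at a given position can be computed in time polynomial in $\log n$.

\subsection{Masking}

Introduce a \emph{key} $s\in\ZZ/t\ZZ$ with binary digits $\xi_0,\dots,\xi_{2d+1}$, where $\xi_0$ is the least significant. Bits are added modulo $2$. The key travels on \emph{key wires}, which carry $\xi_{2d+1}$ and the bits $\xi_j+\xi_{2d+1}$ for $j\le2d$. If $s$ is uniform, each single key wire is independent of $(\xi_0,\dots,\xi_{2d})$.

\begin{lemma}[Masked nodes]\label{lem:mask}
For every relation $\mathcal R\subseteq\{0,1\}^{2d}$, there is a board whose solutions correspond bijectively to the pairs $(s,v)$ with $v\in\mathcal R$, and which displays the key and $v_j+\xi_0$ on its $j$-th side, for $1\le j\le2d$. If $s$ is uniform, the law of the state of each of its nodes does not depend on $v$.
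\end{lemma}

\begin{proof}
Directly at the $j$-th side, add $\xi_0+\xi_j$ to the displayed bit, obtaining $y_j=v_j+\xi_j$. Write the indicator of $\mathcal R$ as a multilinear polynomial modulo $2$, substitute $v_j=y_j+\xi_j$, and expand. For each $j$, each monomial contains at most one of $y_j$ and $\xi_j$. Add the monomials one by one to an accumulator that starts at $\xi_0$, and require the final value to be $\xi_0+1$. This enforces $v\in\mathcal R$, and $(s,v)$ determines all wires.

Use a separate circuit for each operation. Arrange the additions along a line, so that two accumulator wires never meet. Whenever an operation needs a digit or a sum of digits, compute it from the key wires in an adjacent circuit, whose output meets no other wire. Elsewhere, let at most two wires use any node.

Fix $v\in\mathcal R$ and let $s$ be uniform. The bits $y_1,\dots,y_{2d}$ and any one value of the accumulator are independent and uniform. This remains true if some $y_j$ are replaced by the corresponding $\xi_j$. So the inputs of each circuit are either independent uniform bits, or functions of $s$ that do not involve $v$. The final test, with inputs $\xi_0+1$ and $\xi_0$, is of the second kind. The same alternative holds for any two different wires that meet. This proves the claim.
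\end{proof}

Replace every node of the unmasked board by its masked version. On faces lying in a side $+\alpha$ of the whole board, display the key $s+1$ and the bit masked with $s+1$. This only complements the bit and adds a circuit acting on the key, so Lemma~\ref{lem:mask} still applies. At the nodes that output the digits of $i_1+\dots+i_d$, require in addition that these be the digits of $s$. There are finitely many kinds of masked node, and we give them a common size that depends only on $d$.

The key is the same throughout the new board, and equals $i_1+\dots+i_d$. The solutions therefore still correspond bijectively to the pieces, and they match exactly when the pieces do. Moreover,
\begin{equation}\label{eq:balance}
\text{for each node, the multiset of its states as $i$ varies does not depend on $a$.}
\end{equation}
In the first case of \eqref{eq:types}, which includes the nodes tying $s$ to $i$, the states do not involve $a$ at all. In the second case, fix $i_\alpha$. The unmasked state is then fixed, while $s$ is equidistributed as the other indices vary, because $d\ge2$. So \eqref{eq:balance} follows from Lemma~\ref{lem:mask}.

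\subsection{Tiles and the fixed point}

Stretch the masked board by replacing each node with a cube of side $10R+1$. This cube has the node at its centre, straight wires from there to its $2d$ faces, and zeros elsewhere. The stretched board has side $P$, which is $n$ times a constant depending only on $d$ and $R$.

A \emph{base tile} consists of a position in $(\ZZ/P\ZZ)^d$ and a state allowed at that position. Two base tiles match if their positions are consecutive and their shared bits agree. Let $A(M,n)$ be the set of valid patterns of base tiles on $[-R,R]^d$. Such a \emph{window} is a Wang tile whose colours are its overlaps with the neighbouring windows. The set is non-empty, since it contains the windows that avoid all wires. A colour is described by a position and a bounded number of bits. We choose $b=O(\log n)$, independently of $M$, to hold this description.

Membership in $A(M,n)$ is decided by an algorithm that takes $M$ as an input and, for fixed $M$, runs in time polynomial in $\log n$. It rejects if $n$ is too small for the layout. By Kleene's recursion theorem, there is a machine $M$ that, on input $(n,a)$, obtains its own description and runs this algorithm. For large $n$, it halts within $\sqrt n$ steps. Then $A_M=A(M,n)$, and we call this set $A$. Put $L=tP$.

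Let $S(a)$ be the pattern of windows over the $t^d$ stretched solutions of the pieces of $a$. Within distance $2R$ outside this block there are only straight wires and zeros, so these windows are determined by $a$. A valid pattern of windows on a box is the same thing as a valid pattern of base tiles on its $R$-neighbourhood. In such a pattern, the positions locate the boards, and the indices $i$ locate the macro-tiles. This proves injectivity, (T1) and (T2).

For (T3), consider valid windows on the shell $Q^{+1}\setminus Q$. The shell sites whose windows contain a given site form the intersection of the shell with a cube of side $2R+1$. This intersection is connected, because $d\ge2$ and the sides of $Q^{+1}$ are at most $R+2$. Hence the windows agree wherever they overlap. Every site, and every adjacent pair of sites, in a window centred in $Q$ also lies in a window centred in the shell. The windows on $Q$ are therefore determined and valid.

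For (T4), the pattern $x|_{v+[-R,R]^d}$ is determined by the base tiles within distance $2R$ of $v$. These are determined by $v\bmod P$ and the state of the node whose stretched cube contains $v$. Summing first over the sites $v$ with a given residue modulo $P$, we obtain (T4) from \eqref{eq:balance}. \qed

\section{Proof of the coarse-graining theorem}\label{apx:rg}

We prove Theorem~\ref{thm:rg}. Constants $C$ depend only on $d$ and $L$, and $\tau_*$ is large in comparison with them. There are at most $C^j$ sets of size $j$ that are $\ell$-connected and contain a given site. An $\ell$-connected set is \emph{small} if it has fewer than $m$ sites. The \emph{root} of a small set is its lexicographically first site, in any lift to $\ZZ^d$.

\subsection{Erasing small clusters}

Let $\gamma$ be small. Start with its sites, regarded as boxes, and repeatedly replace two boxes at distance at most $1$ by the smallest box containing both. The outcome does not depend on the order, and the sides of each box are at most the number of sites of $\gamma$ in it. The union $Q(\gamma)$ of the final boxes thus lies in $\gamma^{+m}$ and has at most $|\gamma|^d$ sites.

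If $\gamma$ is a cluster of $x$, the shell around each box has no holes and meets no other box. It is connected, so it has a single label. We \emph{fill} each box with the unique pattern without holes that fits its shell, using (T3) for tile labels. After this, $\gamma^{+\ell}$ has no holes and carries a single label. Call $\gamma$ \emph{erasable} if that label is strong. Since $\ell=10m$, filling one cluster affects neither the weight nor the erasability of another.

Let $\bar x$ be obtained by filling all erasable clusters. It is \emph{reduced}, meaning that it has no erasable cluster. Call the holes and the weakly labelled sites of $\bar x$ its \emph{obstacles}.

Fix a reduced $\bar x$. A configuration $x$ that reduces to it is specified by a family of small sets $\gamma$, at mutual distances greater than $\ell$ and with no obstacle in $\gamma^{+\ell}$, together with a pattern on each $Q(\gamma)$ that fits $\bar x$ and has hole set $\gamma$. By the uniqueness in (T3), every such choice reduces to $\bar x$. The total weight of these configurations is therefore $W(\bar x)\,\Xi(\bar x)$, where $\Xi$ is the partition function of a hard-core gas of small sets. The activity $\zeta(\gamma,\bar x)$ is the sum, over the patterns on $Q(\gamma)$, of $w(\gamma,\cdot)$ times the ratio of the field factors. It is zero if $\gamma^{+\ell}$ contains an obstacle. It depends only on $\bar x|_{\gamma^{+\ell}}$, and
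\[
|\zeta(\gamma,\bar x)|\le\big(|\cA|e^{2\eta+1}\big)^{m^d}e^{-\tau|\gamma|}\le e^{-\tau|\gamma|/2}.
\]
For a gas with this bound and large $\tau$, the theorem of Koteck\'y and Preiss~\cite{KP} gives
\[
\log\Xi(\bar x)=\sum_{Y\ \ell\text{-connected}}\phi(Y,\bar x),\qquad|\phi(Y,\bar x)|\le\psi(Y):=e^{-\tau|Y|/4}.
\]
Here $\phi(Y,\bar x)$ collects the terms of the expansion with union $Y$. It is a translation-covariant holomorphic function of the activities of the subsets of $Y$.

Let $g(v)$ be the sum of $\phi(Y,\bar x)$ over the small sets with root $v$. It is a fixed function of the pattern of $\bar x$ within distance $R$ of $v$, and $|g(v)|\le e^{-\tau/5}$. Put $f(v)=h(\bar x_v)-g(v)$, with $h=0$ at holes.

We make the other terms positive by a device used in~\cite{DKS}. For $|Y|\ge m$, write
\[
e^{\phi(Y,\bar x)}=e^{-2\psi(Y)}\big(1+\kappa(Y,\bar x)\big).
\]
Then $|\kappa|\le4\psi$, and $\kappa\ge\psi$ in the real case. Expand the product of the factors $1+\kappa$ as a sum over families $\cM$ of such sets, which we call \emph{marks}. Apart from the constant $K=\prod_{|Y|\ge m}e^{-2\psi(Y)}$, the pair $(\bar x,\cM)$ has the non-negative weight
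\begin{equation}\label{eq:marked}
\prod_ve^{-f(v)}\prod_{\gamma\text{ a cluster of }\bar x}w(\gamma,\bar x)\prod_{Y\in\cM}\kappa(Y,\bar x).
\end{equation}

\subsection{The coarse configuration}

We define $x'$ from $(\bar x,\cM)$. Let $B$ be a hole if some cell $C_{B'}$ with $|B'-B|\le3$ contains an obstacle or a site of a mark. Otherwise, $\bar x$ has a single strong label $\lambda$ on these $7^d$ cells. If $\lambda$ is blank, put $x'_B=\blank$. If not, (T2) gives an offset $u$ and a macro-tile $S(a)$ on $u+C_B$, and we put $x'_B=((\lambda,u),a)$. By (T2), two symbols at distance $1$ have the same label. By (T1), $x'$ is a configuration. The blocks of its symbols are disjoint, and they cover every cell at distance at least $2$ from its holes.

By (T4), the sum of $f$ over the block of a symbol depends only on the old label $\lambda$. Call this sum $h^*(\lambda)$. The bound on $g$ gives \eqref{eq:flow}, and hence $|c|\le3L^d$.

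Now fix a configuration $x'$ over the new labels, and sum \eqref{eq:marked} over the pairs that produce it. Call a cell \emph{free} if it is within distance $1$ of a hole of $x'$. On the other cells, $\bar x$ is prescribed by $x'$ and there are no marks. The remaining constraints are, for each $B$, that
\begin{itemize}
\item the edges meeting $C_B$ obey the rules for configurations;
\item no erasable cluster meets $C_B$;
\item the rule above returns $x'_B$.
\end{itemize}
Each constraint involves only cells within distance $3$ of $B$. It holds automatically if none of these cells is free. Otherwise, it involves the free cells of just one cluster of $x'$, because different clusters are more than $\ell$ apart.

Each mark and each cluster of $\bar x$ lies in the cells of a single cluster of $x'$. Each site not covered by a block lies in a free cell. The sum therefore factorizes into a factor $e^{-h^*}$ for each symbol and a factor for each cluster $\gamma'$ of $x'$. The latter is the sum, over the permitted patterns and marks on the free cells of $\gamma'$, of the product of the associated factors $w$ and $\kappa$ and the factors $e^{-f(v)}$ of the uncovered sites. We define $w'(\gamma',x')$ to be this sum times $e^{c|\gamma'|}$.

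The definition involves only cells within distance $7$ of $\gamma'$, and hence only $x'$ within distance $8$ of $\gamma'$. So (M1), (M2), (a) and (b) hold.

\subsection{Bounds on the new weights}

Assign a \emph{cost} of $\tau$ to each hole of $\bar x$, of $\eta$ to each weak site, and of $\tau/8$ to each site of each mark. We claim that the total cost within distance $L$ of any obstacle or marked site $v$ is at least $m\tau/8$.

An $\ell$-connected set that is not small has at least $m$ sites within distance $R$ of each of its sites. This proves the claim if $v$ is marked. It is also clear if there are $m$ holes within distance $L$ of $v$. In the remaining case, the clusters that meet the cube $\Lambda$ of radius $L/2$ about $v$ are all small and have fewer than $m$ holes in total. Filling them changes fewer than $m^d$ sites and leaves $\Lambda$ with a single label. This label is weak. Indeed, if there is such a cluster, it is not erasable, and if there is none, $v$ itself is a weak site. So $\Lambda$ contains at least $L^d-m^d\ge m^{d+1}$ weak sites, whose cost is at least $m\tau/8$.

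At least $7^{-d}|\gamma'|$ cells of $\gamma'$ contain an obstacle or a marked site. Apply the claim in each of them. No cost is counted more than $3^d$ times, so every term of $w'(\gamma',x')$ has total cost at least
\[
\frac{m\tau}{8\cdot21^d}\,|\gamma'|=3\tau|\gamma'|.
\]
Weak sites are never covered by blocks, so their field factors do occur in this term. Its absolute value is therefore at most
\[
e^{C|\gamma'|}e^{-3\tau|\gamma'|}\prod_{Y}4e^{-\tau|Y|/8},
\]
where the product is over its marks. The sum of this product over all families of marks in the cells of $\gamma'$ is at most $e^{C|\gamma'|}$. There are at most $(|\cA|+1)^{C|\gamma'|}$ patterns on the free cells. Since $\tau\ge\tau_*\log(|\cA|+1)$, we obtain $|w'(\gamma',x')|\le e^{-2\tau|\gamma'|}$. The upper bounds so far have used only the hypotheses of (e), so (e) holds as well.

For the lower bound, suppose that $w'(\gamma',x')$ has a non-zero term. Replace its marks by the $\ell$-clusters of their union. This gives another non-zero term, in which the marks are disjoint. By (M3), the bound $\kappa\ge\psi$ and the boundedness of $f$, this term is at least $e^{-b'|\gamma'|}$, with $b'$ independent of $N$. Thus $W'$ satisfies (M3).

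\subsection{The coupling}

Sample $(\bar x,\cM)$ according to \eqref{eq:marked}, which determines $x'$. Then sample $x$ from its conditional law given $\bar x$. In the hard-core gas, a small set $\gamma$ is present with conditional probability at most $e^{-\tau|\gamma|/2}$ given all the other sets. The sum of these bounds over the sets with a given root is at most $e^{-\tau/4}$. So, given $(\bar x,\cM)$, the roots of the erased clusters can be included in a Bernoulli set $E$ of density $e^{-\tau/4}$. The conditional law of $E$ does not depend on $(\bar x,\cM)$, so $E$ is independent of $x'$. Since $x=\bar x$ outside $E^{+R}$, this proves (c).

Finally, if $W(x)>0$, then $(\bar x,\varnothing)$ has positive weight in \eqref{eq:marked}. The configuration $x'$ that it produces satisfies (d). \qed

\end{document}
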